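\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\title{Groups containing topological expanders of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\newtheorem{guess}[proposition]{Guess}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SL}{\textup{SL}}
\newcommand{\Fl}{\textup{Fl}}
\newcommand{\st}{\textup{st}}
\newcommand{\sd}{\textup{sd}}
\newcommand{\supp}{\textup{supp}}
\newcommand{\dist}{\textup{dist}}
\newcommand{\sTO}{{}_s\textup{TO}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}

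\begin{document}
\maketitle

\begin{abstract}
We prove a high dimensional version of Gromov's theorem that finitely generated groups can contain expanders. For every $q$ we construct a finitely generated group with a Cayley graph whose flag complex contains a $q$-dimensional topological expander. The expander appears at every scale, so the $q$-dimensional topological overlap profile, in the sense of Hume, is linear. It follows that a single finitely presented group contains topological expanders of all dimensions. Graphical small cancellation requires large girth and does not apply here. We replace it with a small cancellation construction whose relators are congruence quotients of right-angled buildings, labelled by random bilinear forms.
\end{abstract}

\section{Introduction}
Gromov's construction of a finitely generated group which weakly contains an expander \cite{Gr03,AD} is one of the main sources of counterexamples in coarse geometry. Osajda later embedded expanders isometrically in Cayley graphs \cite{Os20}, and the embedding theorems of Higman and Sapir carry these examples into finitely presented groups \cite{Hi,Sa}. In particular, the separation profile of Benjamini--Schramm--Tim\'ar need not be sublinear for a group \cite{BST,Hu17}.

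Gromov also introduced a high dimensional notion of expansion, based on the overlap of continuous maps to $\R^q$ \cite{Gr10}. Bounded degree examples were found by Kaufman--Kazhdan--Lubotzky for $q=2$ and by Evra--Kaufman for all $q$ \cite{KKL,EK}. Hume \cite{Hu24} turned this notion into a family of coarse invariants, as follows. For a finite simplicial complex $Z$ with $|Z|$ vertices, let $\sTO^q(Z)$ be the least $k$ for which some continuous map $Z\to\R^q$ has every fibre meeting at most $k$ closed simplices. A bounded degree sequence of $q$-dimensional complexes with $|Z_n|\to\infty$ and $\inf_n\sTO^q(Z_n)/|Z_n|>0$ is a \textbf{$q$-dimensional topological expander}. The \textbf{topological overlap profile} of a bounded degree complex $X$ is
\[
\sTO^q_X(r)=\max\{\sTO^q(Z)\ :\ Z\textup{ a subcomplex of }X,\ |Z|\leq r\}.
\]
We write $\sTO^q_X(r)\simeq r$ if this function is at least a positive multiple of $r$ for all large $r$. It can never grow faster than this.

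The largest lower bounds for groups in \cite{Hu24} are of the form $r/\ln(1+r)^q$. Our goal is to show that groups can contain topological expanders of any dimension. We write $\Fl(Y)$ for the flag complex of a graph $Y$, and $\Fl(G,T)$ for the flag complex of the Cayley graph of $G$ with respect to $T$.

\begin{theorem}\label{thm:main}
For every $q\geq1$ there is a recursively presented group $G$ with a finite generating set $T$ such that $\Fl(G,T)$ contains a $q$-dimensional topological expander as a family of subcomplexes. Moreover,
\[
\sTO^q_{\Fl(G,T)}(r)\simeq r.
\]
\end{theorem}

\subsection{Finitely presented groups}
Since the presentations are recursive, one group can serve in all dimensions.

\begin{corollary}\label{cor:fp}
There is a finitely presented group $\Gamma$ which has, for every $q$, a finite generating set $T_q$ with $\sTO^q_{\Fl(\Gamma,T_q)}(r)\simeq r$. The profile $\sTO^2$ of a triangulated Cayley $2$-complex of $\Gamma$ is linear.
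\end{corollary}

For $\sTO^q$ to be an invariant of a group, it should be computed on a highly connected cocompact complex. In a recent preprint, Bartholdi--Mikhailov prove that every finitely generated recursively presented group embeds in a group of type $F_n$, for any given $n$ \cite{BM}. Their theorem is used only for the next statement.

\begin{corollary}\label{cor:Fn}
For all $n\geq q\geq 1$ there is a finite simplicial complex whose universal cover $X$ is $n$-connected and satisfies $\sTO^q_X(r)\simeq r$.
\end{corollary}

\subsection{Comparison with the graphical case}
The constructions in \cite{Gr03,AD,Os20} label the edges of a graph of large girth at random and impose its cycles as relations. The girth assumption is a real restriction, as Willett--Yu point out \cite[\S7]{WY}. In our setting every edge lies in triangles, so independent labels would impose all relations of length three. Nor can we appeal to a general embedding theorem, since a counting argument shows that some families of cubic graphs admit no regular map into any finitely generated group \cite{TD}.

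Taking products of known examples does not help directly either. A product of two expander graphs of equal size projects to a factor, and every graph maps to the plane with bounded fibres. Hence the product is not a $2$-dimensional topological expander.

\subsection{The two steps of the proof}
We first construct a new family of topological expanders. They are Cayley graphs of congruence quotients of a graph product of finite cyclic groups, and their expansion survives the deletion of a small proportion of the vertices.

\begin{theorem}\label{thm:exp}
For every $q\geq1$ there are $\varepsilon>0$ and a bounded degree sequence of finite graphs $(Y_k)$, with $|Y_k|\to\infty$ and $|Y_{k+1}|/|Y_k|$ bounded, such that
\[
\sTO^q\big(\Fl(Y_k\setminus B)^{\leq q}\big)\geq\frac{\varepsilon}{2q+2}|Y_k|
\]
for every set $B$ of at most $\frac\varepsilon2|Y_k|$ vertices.
\end{theorem}

The main step is to place these graphs in a group.

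\begin{theorem}\label{thm:emb}
The graphs in Theorem \ref{thm:exp} can be chosen so that there are a finitely generated recursively presented group $G$ and $1$-Lipschitz maps $\phi_k:Y_k\to G$, each injective outside a set of at most $\frac\varepsilon2|Y_k|$ vertices.
\end{theorem}

The vertices of $Y_k$ are matrices over a finite ring of characteristic $p$. We choose a random $\FF_p$-bilinear form $\theta$ and label $x$ by the restriction of $\theta(x\,\cdot,x\,\cdot)$ to a subspace of bounded dimension. Neighbouring labels are then strongly correlated, so few labelled triangles occur, and these fit into a finite negatively curved complex. On the other hand, two distinct long paths are very unlikely to have matching labels, even along a small proportion of their length. This gives enough small cancellation to impose all the $Y_k$ as relators simultaneously.

Several ingredients adapt earlier ideas. The homological approach to overlap is Gromov's \cite{Gr10}. Our spectral estimate follows Sarnak--Xue \cite{SX,DSV}, and Lemma \ref{lem:dec} is a robust form of a decomposition due to Dymara--Januszkiewicz \cite{DJ}. The induction on dimension in Lemma \ref{lem:ind} is modelled on Osajda's construction of hyperbolic Coxeter groups \cite{Os13}. Our notion of curvature is that of Januszkiewicz--\'Swi\k{a}tkowski \cite{JS}, and the final diagram argument is in the tradition of Ol'shanskii and Ollivier \cite{Ols,Oll}.

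\subsection{Questions and guesses}
We do not obtain groups with a finite classifying space, and we make no claim that the maps $\phi_k$ are coarse embeddings.

\begin{question} For $q\geq2$, is there a closed aspherical manifold whose universal cover has linear profile $\sTO^q$? \end{question}

Our relators are locally negatively curved, and we suspect that some such condition is needed.

\begin{guess} No finitely generated group weakly contains an infinite family of finite quotients of a fixed affine building of dimension at least $2$. \end{guess}

\subsection{Plan of the paper}
Section \ref{sec:prelim} collects facts about flag complexes and graph products. We construct the graphs $Y_k$ in \S\ref{sec:quot} and prove Theorem \ref{thm:exp} in \S\ref{sec:exp}. The labelling is defined and chosen in \S\ref{sec:label}. In \S\ref{sec:group} we prove Theorem \ref{thm:emb} and deduce the remaining results.

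\section{Flag complexes and graph products}\label{sec:prelim}
Let $\Lambda$ be a finite graph with vertex set $S$. The empty set counts as a clique, and $\st(s)$ consists of $s$ and its neighbours. A \textbf{hole} is an induced cycle of length at least $4$.

\begin{definition}
Given a family $\cA$ of cliques, let $N(\cA)$ be the set of cliques which meet every member of $\cA$. Sets of this form are \textbf{basic}. A set of cliques is \textbf{connected} if it is connected under the relation of inclusion.
\end{definition}

Note that intersections of basic sets are basic.

\begin{lemma}\label{lem:basic}
Suppose that $\Lambda$ has no holes of length at most $2r$, where $r\geq3$.
\begin{enumerate}
\item[(i)] Every non-empty basic set is connected.
\item[(ii)] Let $N_1,\ldots,N_h$ be a cyclic sequence of basic sets with $3\leq h\leq r$. If any two consecutive terms intersect, then some three consecutive terms have a common element.
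\end{enumerate}
\end{lemma}
\begin{proof}
A hole has at most two vertices in any clique, so the subgraph $H$ induced on a union of at most $r$ cliques is chordal. By \cite{Ga}, the maximal cliques of $H$ are the nodes of a tree in which those containing a given vertex $a$ span a subtree $T_a$. The intersection
\[
\bigcap_{\alpha\in\cA}\ \bigcup_{a\in\alpha\cap H}T_a
\]
is a subtree. Its nodes are the maximal cliques of $H$ lying in $N(\cA)$, and the intersection of the two ends of any of its edges also lies in $N(\cA)$. Applying this to two cliques of $N(\cA)$ proves (i).

For (ii), build $H$ from one clique in each $N_i\cap N_{i+1}$. We obtain a cyclic sequence of subtrees in which consecutive terms meet. Intersection graphs of subtrees are chordal, so some three consecutive terms meet pairwise. Three such subtrees have a common node.
\end{proof}

Let $p$ be an odd prime and $F=\FF_p$. The \textbf{graph product} $W$ is generated by copies $K_s$ of $(F,+)$, for $s\in S$, where $K_s$ and $K_u$ commute whenever $s$ and $u$ are adjacent. Put $K_\sigma=\langle K_s:s\in\sigma\rangle$ for $\sigma\subseteq S$. The non-trivial elements of $K_s$ are the \textbf{letters of type} $s$. A word is \textbf{reduced} if any two letters of the same type $s$ are separated by a letter whose type is not in $\st(s)$. Each $w\in W$ is represented by a reduced word, which is unique up to swapping commuting letters \cite{Gre}. We write $|w|_s$ for its number of letters of type $s$, and $\supp(w)=\{s:|w|_s>0\}$.

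An element is \textbf{spherical} if it lies in $K_\tau$ for a clique $\tau$. Let $C_0$ be the number of spherical elements. These elements generate $W$, and the multiplication tables of the finite groups $K_\tau$ are defining relations.

A \textbf{route} is a finite sequence of spherical elements, called steps. It is \textbf{reduced} if its steps are non-trivial and their letters together form a reduced word. Among the shortest routes with a given product there is a reduced one, because merging two letters of the same type keeps every step spherical.

\begin{lemma}\label{lem:thick}
Suppose that $\Lambda$ has no holes of length at most $2r$, where $r\geq6$. Then the Cayley graph of $W$ with respect to the spherical elements has no holes of length at most $r$.
\end{lemma}
\begin{proof}
Consider the complex whose simplices are the subsets of the cosets $wK_\tau$, where $\tau$ is a clique. It is simply connected. Non-trivial spherical elements span a simplex in the link of $1$ exactly when the union of their supports is a clique, so this link is flag. It has no holes of length at most $r$, by Lemma \ref{lem:basic}(ii) applied to sets of the form $\{\tau:\tau\supseteq\supp(w)\}$. A simply connected complex with such vertex links is $(r+1)$-systolic, and so itself has no holes of length at most $r$ \cite[\S1]{JS}.
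\end{proof}

\section{Congruence quotients}\label{sec:quot}
Given $\Delta$, fix an odd integer $d\geq(\Delta+1)^3+2$ and set $n_0=n_0(\Delta)=(d+1)(\Delta+1)^2$. In this section $\Lambda$ has degree at most $\Delta$ and at least $n_0$ vertices, and $p$ is sufficiently large in terms of $\Lambda$. It is important that $d$ and $n_0$ do not depend on $|S|$.

\subsection{A representation by transvections}

\begin{lemma}\label{lem:vec}
There are vectors $v_s\in F^d$ and linear forms $\varphi_s$ on $F^d$ such that
\begin{enumerate}
\item[(i)] $\varphi_s(v_u)=0$ if and only if $u\in\st(s)$;
\item[(ii)] any $d$ of the $\varphi_s$ are linearly independent;
\item[(iii)] every set of $n_0$ vertices has a subset $\sigma_0$ of $d+1$ pairwise non-adjacent vertices such that the $v_s$ with $s\in\sigma_0$ span $F^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $p$ is large it suffices to work over $\mathbb Q$. Identify $S$ with a set of integers and $\mathbb Q^d$ with the polynomials of degree less than $d$, and let $\varphi_s$ be evaluation at $s$. This gives (ii). Choose $v_s$ generically in the space $U_s$ of polynomials vanishing on $\st(s)$. This gives (i).

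Any $n_0$ vertices include $d+1$ with pairwise disjoint stars. For two of these we have $U_s+U_u=\mathbb Q^d$, so a proper subspace contains at most one of the corresponding spaces. We can therefore choose greedily a basis of vectors lying in distinct $U_s$. Thus (iii) holds generically.
\end{proof}

Put $X_s=v_s\otimes\varphi_s$, and let $(t_s)_{s\in S}$ be indeterminates. Sending $a\in K_s$ to $1+at_sX_s$ defines a homomorphism $\rho:W\to\SL_d(F[t])$. For related linear representations, see \cite{BN,Tr}.

\begin{lemma}\label{lem:deg}
The degree of $\rho(w)$ in $t_s$ is $|w|_s$. In particular, $\rho$ is injective.
\end{lemma}
\begin{proof}
The degree is clearly at most $|w|_s$. Partially order the positions of a reduced word for $w$ by the transitive closure of the following relation: $i$ precedes $j$ if $i<j$ and their types are equal or non-adjacent. Expand $\rho(w)$ as a sum over subwords. The term of a subword is non-zero exactly when its consecutive types are distinct and non-adjacent. Every such subword is a chain. Since the word is reduced, every maximal chain is such a subword.

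List the types, starting with $s$. For each type in turn, select all positions of that type which are comparable with everything selected so far. The result is a maximal chain containing all letters of type $s$. By induction along the list, no other chain has the same number of letters of each type. Hence its term does not cancel.
\end{proof}

\subsection{Specialisation}
Let $\rho_0:W\to\SL_d(F)$ be obtained by setting every $t_s=1$. By Lemma \ref{lem:vec}(ii), distinct spherical elements have distinct images under $\rho_0$. For large $k$ put
\[
R_k=F\times\FF_{p^k},\qquad Q_k=\SL_d(R_k),
\]
and view $F^d$ as an $F$-subspace of $R_k^d$. The \textbf{level} $\ell_k$ is the largest power of $2$ satisfying $(C_0p^d)^{2\ell_k}\leq p^{k/2}$. It is comparable to $k$.

A choice of elements $c_s\in\FF_{p^k}$ gives a specialisation $t_s\mapsto(1,c_s)$, and so a homomorphism $\rho_k:W\to Q_k$. Let $E_\sigma$ be the orthogonal projection of $\ell^2(Q_k)$ onto the functions which are constant on left cosets of $\rho_k(K_\sigma)$.

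\begin{proposition}\label{prop:quot}
For all large $k$ the $c_s$ can be chosen, by a finite search, so that the following hold.
\begin{enumerate}
\item[(Q1)] If $u_0=1,u_1,\ldots,u_r$ are the partial products of a reduced route and $1\leq r\leq2\ell_k$, then $\rho_k(u_r)F^d\not\subseteq\sum_{i<r}\rho_k(u_i)F^d$. In particular $\rho_k(u_r)\neq1$.
\item[(Q2)] If $|\sigma|\geq n_0$, then $\rho_k(K_\sigma)=Q_k$.
\item[(Q3)] $\|E_\sigma E_{\sigma'}-E_{\sigma\cup\sigma'}\|\leq120|S|^2p^{-1/6}$ for all $\sigma,\sigma'\subseteq S$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1: the choice.} Given a route as in (Q1), let $s$ be the type of a letter in its last step. By Lemma \ref{lem:deg} there is some $y\in F^d$ for which $\rho(u_r)y$ has larger degree in $t_s$ than every $\rho(u_i)$ with $i<r$. So the vectors $\rho(u_r)y-\sum_{i<r}\rho(u_i)y_i$, with $y_i\in F^d$, are non-zero. Over all routes there are at most $2\ell_kp^{k/2}$ of them, and each has total degree at most $2\ell_k|S|$. By the Schwartz--Zippel lemma, random $c_s$ satisfy (Q1) with probability tending to $1$.

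With probability tending to $1$, each product $c_sc_u$ with $s\neq u$ also generates the field $\FF_{p^k}$. We fix any choice with these two properties.

\textbf{Step 2: generation.} Let $s,u$ be distinct and non-adjacent. Then $K_s*K_u$ acts trivially on $\ker\varphi_s\cap\ker\varphi_u$. In a suitable basis of the complementary plane $\langle v_s,v_u\rangle$, its letters act by
\begin{equation}\label{eq:sl2}
\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\az&1\end{pmatrix},\qquad\textup{where }z=\varphi_s(v_u)\varphi_u(v_s)t_st_u.
\end{equation}
Dickson's theorem \cite[Theorem 2.8.4]{Go} says that, for $p\geq5$, these matrices generate $\SL_2(\FF_{p^k})$ when $z$ is specialised to a generator of that field. Hence, for $\sigma_0$ as in Lemma \ref{lem:vec}(iii), the image of $K_{\sigma_0}$ in either factor of $Q_k$ is generated by full transvection groups $\{1+aX_s\}$, with $a$ ranging over the relevant field. It is irreducible, since a non-zero invariant subspace contains some $v_s$ with $s\in\sigma_0$, and therefore all of them.

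McLaughlin proved that, over a field other than $\FF_2$, an irreducible group generated by full transvection groups is special linear or symplectic \cite{Mc}. As $d$ is odd, $K_{\sigma_0}$ maps onto both factors of $Q_k$. These factors have no common non-trivial quotient, so (Q2) follows from Goursat's lemma. In the same way,
\[
H:=\rho_k(K_s*K_u)\cong\SL_2(F)\times\SL_2(\FF_{p^k}).
\]

\textbf{Step 3: pairs.} We claim that $\|E_sE_u-E_{\{s,u\}}\|\leq\kappa:=5p^{-1/6}$. The left side vanishes if $u\in\st(s)$. Otherwise we must bound the norm of $E_sE_u$ in each non-trivial irreducible representation $\pi$ of $H$.

Suppose that $\pi$ factors through $\SL_2(F)$. The cosets of the two unitriangular subgroups correspond to non-zero vectors of $F^2$, and two cosets meet when their vectors have determinant $1$. Distinct vectors have one common neighbour if they are independent, and none otherwise. So the incidence matrix has singular values $p$ (once), $\sqrt p$ and $1$, and the norm is at most $p^{-1/2}$.

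In the remaining case $\dim\pi\geq(p^k-1)/2$. Put $n=3k$. The trace of $(E_sE_u)^n$ on $\ell^2(H)$ is $|H|$ times the probability that a product of $2n$ uniform elements, taken alternately from $K_s$ and $K_u$, lies in $\ker\rho_k$. Such a product describes a simple random walk on the $p$-regular Bass--Serre tree. To reach a given $g$ with $|g|_u=h$, the walk must make $n+h$ steps towards $gK_s$. This has probability at most $4^np^{-n-h}$.

By Lemma \ref{lem:deg}, $g$ is determined by its matrix over $F[z]$ in \eqref{eq:sl2}, whose entries have degree at most $h\leq3k$. Let $f$ be the minimal polynomial of the value of $z$ in $\FF_{p^k}$. If $\rho_k(g)=1$ then the matrix is the identity modulo $f$, so its trace is $2$ modulo $f^2$. This leaves at most $p^{h+2}$ choices for the diagonal, which determines the product of the other two entries. A non-zero product has at most $4^hp$ factorisations. If the product is zero then the diagonal is $(1,1)$, and there are at most $2p^{h+1}$ such matrices. In total there are at most $2\cdot4^hp^{h+3}$ possibilities for $g$. As $|H|\leq p^{n+3}$, we get
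\[
\tfrac12(p^k-1)\,\|\pi(E_sE_u)\|^{2n}\leq2(n+1)16^np^6.
\]
For large $k$ this proves the claim.

\textbf{Step 4: subsets.} Put $D_s=1-E_s$ and $D_\sigma=\sum_{s\in\sigma}D_s$. By Step 3, $\|[E_s,E_u]\|\leq2\kappa$ and the non-zero spectrum of $D_s+D_u$ lies in $[1-\kappa,2]$. Therefore $D_sD_u+D_uD_s\geq-\kappa(D_s+D_u)$. Summing gives $D_\sigma^2\geq(1-|S|\kappa)D_\sigma$, so $D_\sigma\geq\frac12(1-E_\sigma)$.

Let $\Pi$ be a product of at most $2|S|$ projections $E_s$ whose set of indices is $\sigma$. Commuting $E_s$ to the front shows that $\|D_s\Pi\|\leq4|S|\kappa$ for $s\in\sigma$. Thus
\[
\|\Pi-E_\sigma\|=\|(1-E_\sigma)\Pi\|\leq8|S|^2\kappa.
\]
Applying this to $\sigma$, $\sigma'$ and $\sigma\cup\sigma'$ gives (Q3).
\end{proof}

\begin{definition}
Let $Y_k$ be the Cayley graph of $Q_k$ with respect to the images of the non-trivial spherical elements. We abbreviate $x\rho_k(w)$ to $xw$, and describe a path in $Y_k$ by its initial vertex and its route.
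\end{definition}

\section{Topological expansion}\label{sec:exp}
Here we prove Theorem \ref{thm:exp}, by means of a homological condition which passes from $\Lambda$ to $Y_k$ and gains one dimension on the way. We write $\widetilde C(\Lambda)$ for the augmented real simplicial chain complex of $\Fl(\Lambda)$.

\subsection{Resilience and overlap}

\begin{definition}
A finite graph $\Lambda$ is \textbf{$(q,n)$-resilient} if there exist a real chain complex $A$ in degrees $-1,\ldots,q$ with $A_{-1}=\R$, a chain map $j:A\to\widetilde C(\Lambda)$ which is the identity in degree $-1$, and a subcomplex $A(\sigma)\supseteq A_{-1}$ for each set $\sigma$ of fewer than $n$ vertices, such that
\begin{itemize}
\item $A(\sigma')\subseteq A(\sigma)$ whenever $\sigma\subseteq\sigma'$,
\item $j(A(\sigma))$ is supported on simplices disjoint from $\sigma$, and
\item $H_i(A(\sigma))=0$ for $-1\leq i<q$.
\end{itemize}
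\end{definition}

Such a graph has at least $n$ vertices. After deleting a set $B$ of at most $n/2$ vertices it is still $(q,n/2)$-resilient, as the complexes $A(\sigma\cup B)$ show.

\begin{lemma}\label{lem:overlap}
If $\Lambda$ is $(q,n)$-resilient and $q\geq1$, then $\sTO^q(\Fl(\Lambda)^{\leq q})\geq n/(q+1)$.
\end{lemma}
\begin{proof}
Let $f:\Fl(\Lambda)^{\leq q}\to\R^q\subset\mathbb S^q$ be continuous. For $y\in\mathbb S^q$, let $\sigma(y)$ be the set of vertices of the closed simplices meeting $f^{-1}(y)$. Suppose for a contradiction that $|\sigma(y)|<n$ for all $y$.

Each $y$ has a neighbourhood on which $\sigma(\cdot)\subseteq\sigma(y)$. Triangulate $\mathbb S^q$ so that each closed star lies in one of these neighbourhoods. For a simplex $c$, let $\sigma(c)$ be the union of the sets $\sigma(y)$ over the closed star of $c$. Then $|\sigma(c)|<n$, and $\sigma(c)$ grows when we pass to a face. By induction on dimension there is a chain map $g$ from the augmented chain complex of $\mathbb S^q$ to $A$, equal to the identity in degree $-1$, with $g(c)\in A(\sigma(c))$.

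Compose $jg$ with subdivision and a simplicial approximation of $f$. We get a self-map $h$ of the chain complex of $\mathbb S^q$. It is the identity on $H_0$, and it is zero on $H_q$ because $f$ is null-homotopic. So its Lefschetz number is $1$. However, $f$ maps the support of $jg(c)$ away from the closed star of $c$, so $c$ does not appear in $h(c)$. This contradicts the Hopf trace formula.
\end{proof}

\subsection{Removing small sets}
We return to the setting of \S\ref{sec:quot} and write $Q=Q_k$. Let $\cL$ be the set of subgroups of the form $\rho_k(K_\sigma)$. For $H\in\cL$ put $\sigma_H=\{s:\rho_k(K_s)\leq H\}$ and $E_H=E_{\sigma_H}$. Set $M=2^{|S|}$ and $\eta=(8M)^{-2}$. Let $\lambda$ be the bound in (Q3). By taking $p$ large we can make $\lambda$ as small as we wish in terms of $|S|$.

A set $U\subseteq Q$ is \textbf{full} if $|C\setminus U|\leq\eta|C|$ for every left coset $C$ of a member of $\cL$ which meets $U$. Unions of full sets are full, so for each $B\subseteq Q$ there is a largest full subset $U(B)$ of $Q\setminus B$.

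\begin{lemma}\label{lem:full}
There is a constant $C_1=C_1(|S|)$ such that $|Q\setminus U(B)|\leq C_1|B|$.
\end{lemma}
\begin{proof}
Put $\eta_H=\eta(2M)^{-|\sigma_H|}$. We enlarge $B$ in steps. A coset $C$ of $H$ is eligible if the current set contains more than $\eta_H|C|$ of its points, but not all of them. At each step we add an eligible coset with $|\sigma_H|$ maximal. When none remains, the complement is full. Let $a_H$ be the total size of the cosets of $H$ which were added, and put $a=\sum_Ha_H$.

We bound the total size of the intersections of added cosets of $H$ with previously added cosets of $H'$. It is zero if $H'\geq H$, and at most $a_{H'}$ if $H'<H$. Otherwise put $J=\langle H,H'\rangle$. Let $f$ be the indicator function of the added cosets of $H$. Within each coset of $J$, let $f'$ be the indicator function of the cosets of $H'$ added before the last added coset of $H$ (and zero if there is none). At that moment the coset of $J$ was neither eligible nor fully covered. So $E_Jf'\leq\eta_J\leq\eta_H/2M$, and (Q3) gives $\langle f,f'\rangle\leq\eta_Ha_H/2M+\lambda a$. Summing over $H'$,
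\[
\tfrac12\eta_Ha_H\leq|B|+\sum_{H'<H}a_{H'}+M\lambda a.
\]
Induction on $|\sigma_H|$ yields $a\leq C(|B|+\lambda a)$ with $C=C(|S|)$. If $\lambda\leq1/2C$, then $a\leq2C|B|$.
\end{proof}

Let $U$ be full and non-empty. Let $\cF_H\subseteq\R^U$ be the space of functions which are constant on each set $xH\cap U$. Let $\cF^H$ be the orthogonal complement of $\sum_{J>H}\cF_J$ in $\cF_H$, where $J$ ranges over $\cL$.

\begin{lemma}\label{lem:dec}
For every $H\in\cL$ we have $\cF_H=\bigoplus_{J\geq H}\cF^J$.
\end{lemma}
\begin{proof}
The spaces on the right span $\cF_H$, by downward induction. To see that they are independent, take $f\in\cF^H$ and $f'\in\cF^{H'}$ with $H\neq H'$. By symmetry we may assume that $J=\langle H,H'\rangle$ is larger than $H$, so that $f\perp\cF_J$.

Extend $f$ and $f'$ to $Q$ so that they are constant on cosets of $H$ and $H'$ respectively, and vanish on the cosets missing $U$. Each has at most a proportion $\eta$ of its squared norm outside $U$. Hence $\|E_Jf\|=\|E_J(f1_{Q\setminus U})\|\leq\sqrt\eta\|f\|$. By (Q3),
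\[
|\langle f,f'\rangle_U|\leq\frac{\lambda+\sqrt\eta+\eta}{1-\eta}\|f\|_U\|f'\|_U\leq\frac1{2M}\|f\|_U\|f'\|_U.
\]
Since $|\cL|\leq M$, the sum is direct.
\end{proof}

\subsection{Gaining a dimension}

\begin{proposition}\label{prop:gain}
If $\Lambda$ is $(q-1,n_0)$-resilient, then $Y_k$ is $(q,\varepsilon|Y_k|)$-resilient for all large $k$, where $\varepsilon=1/C_0C_1$.
\end{proposition}
\begin{proof}
Let $A$, $j$ and $A(\sigma)$ be the data for $\Lambda$. If $H\neq Q$ then $|\sigma_H|<n_0$ by (Q2), and we set $A^H=A(\sigma_H)$. We also set $A^Q=A_{-1}$. Thus $A^J\subseteq A^H$ whenever $H\leq J$.

For a non-empty full set $U$, let $A[U]$ be the complex of functions $c:Q\to A$ which are supported on $U$ and satisfy
\[
\sum_{x\in C}c(x)\in A^H\quad\textup{for every }H\in\cL\textup{ and every left coset }C\textup{ of }H.
\]
Clearly $A[U]$ increases with $U$. Its elements are the linear maps $\R^U\to A$ taking each $\cF_H$ into $A^H$, so Lemma \ref{lem:dec} gives
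\[
A[U]\cong\bigoplus_{H\in\cL}\textup{Hom}(\cF^H,A^H).
\]
The summands with $H\neq Q$ are exact in degrees less than $q-1$. The remaining one is a copy of $\R$ in degree $-1$, detected by $c\mapsto\sum_xc(x)$. Raise all degrees by one and use this sum as an augmentation. The resulting complex $A'[U]$ is exact in degrees less than $q$.

Next we define a chain map $j':A'[Q]\to\widetilde C(Y_k)$. Choose a point in each coset $xK_\tau$, where $\tau$ is a non-empty clique. Sending $\tau$ to this point gives a simplicial map $\psi_x$ from the barycentric subdivision of $\Fl(\Lambda)$ to the closed star of $x$ in $\Fl(Y_k)$. For $c$ of new degree $i\geq0$ put
\[
j'(c)=(-1)^i\sum_x x*\psi_x\big(\sd\,j(c(x))\big),
\]
where $\sd$ denotes subdivision and $*$ denotes the cone. We have $\partial(x*z)=z-x*\partial z$, so it suffices to check that $\sum_x\psi_x(\sd\,j(c(x)))=0$ when $i\geq1$. Now $\sd\,\tau$ is a signed sum of flags $\{s\}\subset\cdots\subset\tau$. The image of such a flag under $\psi_x$ depends only on $xK_s$, and the coefficients of $\tau$ in the chains $j(c(x))$ sum to zero over this coset. So $j'$ is a chain map.

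Finally, let $|B|<\varepsilon|Q|$, and let $B^+$ consist of $B$ and its neighbours. By Lemma \ref{lem:full}, $U(B^+)$ is non-empty. The image of $A'[U(B^+)]$ is supported within distance $1$ of $U(B^+)$, so it avoids $B$.
\end{proof}

\begin{lemma}\label{lem:ind}
For all $q\geq0$ and $r\geq6$ there is a $\Delta$ such that, for every $n$, some $(q,n)$-resilient graph has degree at most $\Delta$ and no holes of length at most $r$.
\end{lemma}
\begin{proof}
For $q=0$ take graphs with no edges. For the inductive step, take the bound $\Delta$ for $(q-1,2r)$ and a corresponding $(q-1,n_0(\Delta))$-resilient graph $\Lambda$. The graphs $Y_k$ have degree less than $C_0$, and are $(q,n)$-resilient for large $k$. By (Q1), cycles of length at most $r\leq2\ell_k$ in $Y_k$ lift to $W$, so they are not holes by Lemma \ref{lem:thick}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
By Lemma \ref{lem:ind} there are $\Delta$ and a $(q-1,n_0(\Delta))$-resilient graph $\Lambda$ of degree at most $\Delta$ with no holes of length at most $12$. Form the graphs $Y_k$. Their sizes are comparable to $p^{k(d^2-1)}$. By Proposition \ref{prop:gain}, $Y_k\setminus B$ is $(q,\frac\varepsilon2|Y_k|)$-resilient, and Lemma \ref{lem:overlap} applies.
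\end{proof}

We fix these $\Lambda$, $p$, $\varepsilon$ and $Y_k$ for the rest of the paper. We only use indices $k\geq k_0$, where $k_0$ is large enough for all of the above, $\ell_{k_0}\geq1600$ and $2^{1-\ell_{k_0}}\leq\varepsilon/8$.

\section{Labellings by bilinear forms}\label{sec:label}

\subsection{The complex of labels}
Let $m$ be an integer, to be chosen in \S\ref{sec:choice}. Let $V\subset F[t]^d$ be the finite-dimensional space of vectors of degree at most $1$ in each variable. For a clique $\tau$ put
\[
V_\tau=\{y\in V\ :\ \varphi_s(y)\textup{ does not involve }t_s\textup{, for each }s\in\tau\}.
\]
This space contains $F^d$ and is preserved by $\rho(K_\tau)$.

A \textbf{state} is a pair $b=(g,\beta)$, where $g\in\SL_d(F)$ and $\beta:V\times V\to F^m$ is bilinear. Given states $b,b'$ and a spherical element $w$, let $\Sigma(b,b',w)$ be the set of cliques $\tau\supseteq\supp(w)$ such that
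\[
g'=g\rho_0(w)\quad\textup{and}\quad\beta'(y,z)=\beta(\rho(w)y,\rho(w)z)\textup{ for all }y,z\in V_\tau.
\]

\begin{lemma}\label{lem:comp}
Every connected component of $\Sigma=\Sigma(b,b',w)$ is basic.
\end{lemma}
\begin{proof}
The set $\Sigma$ is closed under enlarging cliques, so we may assume that $\emptyset\notin\Sigma$. Fix $\tau_0\in\Sigma$, and let $\Omega$ be the ball of radius $3$ in $\Lambda$ about a vertex of $\tau_0$. As $|\Omega|\leq d$, the forms $(\varphi_s)_{s\in\Omega}$ extend to a basis. Let $(\xi_i)$ be the dual basis of $F^d$. The vectors $\mu\xi_i$, with $\mu$ a squarefree monomial, form a basis of $V$. Say that $s\in\Omega$ owns $\mu\xi_s$ if $t_s$ divides $\mu$. Each basis vector has at most one owner, and for $\tau\subseteq\Omega$ the space $V_\tau$ is spanned by the basis vectors with no owner in $\tau$.

Extend $\beta$ bilinearly to $F[t]^d$ in any way. A clique $\tau\subseteq\Omega$ lies in $\Sigma$ if and only if it contains $\supp(w)$ and contains an owner of $y$ or $z$ for each pair of basis vectors with $\beta'(y,z)\neq\beta(\rho(w)y,\rho(w)z)$. In other words, $\tau$ must meet each member of a certain family of sets of size at most $2$. Replace each non-adjacent pair in this family by its unique vertex in $\tau_0$. We obtain a family $\cA$ of cliques with $\tau_0\in N(\cA)$.

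Every clique in $N(\cA)$ is contained in $\Omega$, so $N(\cA)\subseteq\Sigma$. A subset of a clique in $N(\cA)$ cannot contain the discarded vertex of a non-adjacent pair. Hence any member of $\Sigma$ which is comparable with a member of $N(\cA)$ lies in $N(\cA)$. By Lemma \ref{lem:basic}(i), $N(\cA)$ is the component of $\tau_0$.
\end{proof}

\begin{definition}
The finite complex $\cK$ has the states as its vertices. It has an oriented \textbf{edge} $(b,b',w,N)$ from $b$ to $b'$, with \textbf{step} $w$, for each component $N$ of $\Sigma(b,b',w)$. The reverse of this edge is $(b',b,w^{-1},N)$. A \textbf{triangle} is a closed path of three edges whose steps have product $1$ and whose components have a common element. The unique edge from $b$ to $b$ with step $1$ is \textbf{degenerate}, and we allow it as a side of a triangle.
\end{definition}

Every edge from a state to itself is degenerate, because its step satisfies $\rho_0(w)=1$. If $(b,b_1,w_1,N_1)$ and $(b,b_2,w_2,N_2)$ are edges, then $N_1\cap N_2\subseteq\Sigma(b_1,b_2,w_1^{-1}w_2)$. When non-empty, this intersection is connected by Lemmas \ref{lem:basic} and \ref{lem:comp}. Therefore:
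\begin{itemize}
\item[$(*)$] two edges leaving the same state, whose components $N_1,N_2$ intersect, form a corner of exactly one triangle, and the component of its third side contains $N_1\cap N_2$.
\end{itemize}

A \textbf{diagram} is a triangulated compact connected planar surface, with one boundary circle distinguished, together with a map taking its vertices, edges and triangles to those of $\cK$. The triangulation may have loops and multiple edges. The \textbf{degree} of a vertex is the number of triangle corners at it.

\begin{lemma}\label{lem:seven}
Suppose that all boundary circles of a diagram have length at least $3$. Then there is a diagram, bounded by the distinguished circle and some of the others, which has no loops and in which every interior vertex has degree at least $7$.
\end{lemma}
\begin{proof}
Among diagrams with such a boundary, take one with the fewest triangles. A loop maps to a degenerate edge. Delete the side of the loop away from the distinguished circle, together with the triangle adjoining the loop on the other side. The two remaining sides of this triangle map to the same edge by $(*)$, and we glue them together. This contradicts minimality. So there are no loops, and hence no interior vertices of degree $1$.

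Consider an interior vertex of degree $2\leq h\leq6$, and let $N_1,\ldots,N_h$ be the components of the edges leaving it. If $h=2$, the two opposite sides map to the same edge by $(*)$, and we can remove both triangles. If $h\geq3$, then some $N_{i-1},N_i,N_{i+1}$ have a common element by Lemma \ref{lem:basic}(ii). When $h=3$, $(*)$ lets us replace the three triangles by one. When $h\geq4$, it lets us flip the $i$th edge, which lowers $h$ and preserves the number of triangles. Repeating this leads to a contradiction.
\end{proof}

\subsection{Mapping the graphs to $\cK$}
Let $\theta_k:R_k^d\times R_k^d\to F^m$ be $F$-bilinear, and write $\bar y\in R_k^d$ for the specialisation of $y\in V$. The state $b(x)$ of a vertex $x\in Y_k$ consists of the component of $x$ in $\SL_d(F)$ and the form
\[
(y,z)\mapsto\theta_k(x\bar y,x\bar z).
\]
The \textbf{colour} $\chi(x)$ is the restriction of this form to $F^d\times F^d$.

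If $w$ is spherical, then $\Sigma(b(x),b(xw),w)$ is the set of all cliques containing $\supp(w)$. So there is a unique edge $e(x,w)$ from $b(x)$ to $b(xw)$ with step $w$, and paths in $Y_k$ map to paths in $\cK$. For $w,w'\in K_\tau$, the edges $e(x,w)$, $e(xw,w')$ and $e(x,ww')$ bound a triangle. Hence two paths from $x$ whose routes have the same product in $W$ have homotopic images.

Since $V_\tau$ contains $F^d$ and is $K_\tau$-invariant, the definition of $\Sigma$ gives the following.

\begin{lemma}\label{lem:colour}
Let $x\in Y_k$ and $x'\in Y_{k'}$. If $\cK$ has an edge from $b(x)$ to $b(x')$ with step $w$, then $\chi(x)=\chi(x'w^{-1})$.
\end{lemma}

\subsection{Choosing the forms}\label{sec:choice}
We now rule out large systems of colour coincidences which have short descriptions. The \textbf{cost} of a sequence $z_1,\ldots,z_h$ of vertices of $Y_{k'}$ is
\[
\ell_{k'}+\sum_{i<h}\min\{\dist(z_i,z_{i+1}),\ell_{k'}\}.
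\]
A family of disjoint sets of integers is \textbf{non-crossing} if there are no $i_1<i_2<i_3<i_4$ with $i_1,i_3$ in one set and $i_2,i_4$ in another.

\begin{definition}
Let $x\in Y_k$ and $\ell_{k_0}\leq L\leq\ell_k$. An \textbf{$L$-pattern at $x$} consists of a path $x=x_0,\ldots,x_r$ with reduced route and $r<2L$, a set $I=I_0\sqcup I_1$ of at least $L/40$ indices, and vertices $z_i\neq x_i$ for $i\in I$, subject to two conditions.
\begin{itemize}
\item There is a non-crossing family of pairs $\{i,i'\}$, one for each $i\in I_0$, with $z_i\in Y_k$ and $\dist(z_i,x_{i'})\leq1$.
\item There is a non-crossing partition of $I_1$ such that the vertices $z_i$ of each part lie in a single $Y_{k'}$ with $k'\leq k$, and the sequences formed by the parts have total cost at most $3000L$.
\end{itemize}
The pattern \textbf{occurs} if $\chi(x_i)=\chi(z_i)$ for all $i\in I$.
\end{definition}

The graphs of level $\ell$ have at most $C_2^\ell$ vertices in total, for some constant $C_2$. It follows that there are at most $C_3^L$ $L$-patterns at $x$, where $C_3$ is independent of $x$, $k$ and $m$. Indeed, there are exponentially many paths and non-crossing families. A sequence of $h$ vertices with cost $c$ is described by $O(h+c)$ bits: give the level in unary, name the first vertex, and give each later vertex either by name or by a path from its predecessor.

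The next lemma is the reason for using forms which are bilinear over the small field $F$.

\begin{lemma}\label{lem:prob}
Fix $\theta_{k'}$ for $k'<k$, and choose $\theta_k$ uniformly at random. A given $L$-pattern at a vertex of $Y_k$ occurs with probability at most $p^{-mL/80}$.
\end{lemma}
\begin{proof}
By (Q1) there are $y_i\in F^d$ such that the vectors $u_i=x_iy_i$ are linearly independent over $F$. Regard $\theta_k$ as a linear map on $R_k^d\otimes_FR_k^d$. For each $i\in I$ we find a tensor $T_i$ of rank at most $2$, whose column space contains $u_i$, such that the equation $\chi(x_i)=\chi(z_i)$ prescribes the value $\theta_k(T_i)$.

If $z_i\notin Y_k$, take $T_i=u_i\otimes u_i$. Otherwise put $u_i'=z_iy_i$. If $u_i'\neq\pm u_i$, take $T_i=u_i\otimes u_i-u_i'\otimes u_i'$. Finally, suppose that $u_i'=\delta u_i$ with $\delta=\pm1$. We have $x_i\neq z_i$, and $x_i\neq-z_i$ since $d$ is odd. So there is some $y\in F^d$ with $x_iy\neq\delta z_iy$, and we take
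\[
T_i=x_iy_i\otimes x_iy-z_iy_i\otimes z_iy=u_i\otimes(x_iy-\delta z_iy).
\]

The column spaces of a maximal independent subfamily of the $T_i$ together span every $u_i$. This subfamily therefore has at least $|I|/2\geq L/80$ members, and the values of $\theta_k$ on it are independent and uniform in $F^m$.
\end{proof}

Fix $m$ with $C_2C_3p^{-m/80}\leq\frac12$. Let $B_k$ be the set of vertices of $Y_k$ at which some pattern occurs.

\begin{proposition}\label{prop:forms}
The forms $\theta_k$ can be chosen successively, each by a finite search, so that no $\ell_k$-pattern occurs at any vertex of $Y_k$, and $|B_k|\leq\frac\varepsilon2|Y_k|$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:prob}, the first condition fails with probability at most $2^{-\ell_k}$. The expected value of $|B_k|/|Y_k|$ is at most $\sum_{L\geq\ell_{k_0}}2^{-L}\leq\varepsilon/8$, so the second fails with probability at most $\frac14$.
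\end{proof}

\section{Groups containing the expanders}\label{sec:group}
Fix forms as in Proposition \ref{prop:forms}. Let $G$ be the group generated by the finite set $T$ of edges of $\cK$, with reverse edges inverse to each other. The relators are the triangles of $\cK$ and the images of all closed paths in all the $Y_k$. Since our choices were made by finite searches, these relators are recursively enumerable. Reading the image of a path from $1$ to $x$ defines a $1$-Lipschitz map $\phi_k:Y_k\to G$.

\subsection{Injectivity}
Theorem \ref{thm:emb} follows from Proposition \ref{prop:forms} and the next result.

\begin{proposition}\label{prop:inj}
If $x\neq x'$ are vertices of $Y_k$ with $\phi_k(x)=\phi_k(x')$, then $x\in B_k$.
\end{proposition}

The idea is that a minimal diagram for this equality consists mostly of strips of width one. The edges crossing these strips give colour coincidences, and planarity shows that they have a short description.

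\begin{proof}
\textbf{Step 1: a minimal diagram.}
Apply van Kampen's lemma to the image of a path from $x$ to $x'$. All relators are closed paths in $\cK$, so the edges at each vertex of the van Kampen diagram agree on its state. After padding by triangles with a degenerate side (cf.\ \cite[\S11]{Ols}), we obtain a diagram in our sense. Its distinguished circle reads a path in $Y_k$ from $x$ to $x'$, and every other circle reads a closed path in some $Y_{k'}$. We identify boundary vertices with the corresponding vertices of these graphs, and call the initial vertex of each path its \textbf{base}.

Choose such a diagram with least total boundary length $P$. Any boundary path may be replaced by another whose route has the same product in $W$, and a circle with trivial product may be filled in. So each route is a shortest one for its product, and we may assume that it is reduced. By (Q1), each closed path in $Y_{k'}$ has length greater than $2\ell_{k'}$. The distinguished path has length at least $3$, since its product is a non-trivial element of $\ker\rho_0$. By Lemma \ref{lem:seven} we may assume that there are no loops and that interior vertices have degree at least $7$.

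Let $n$ be the number of boundary circles. The steps around a disc have trivial product, so $n\geq2$. Thus $P\geq\ell_{k_0}(n-1)\geq800n$.

\textbf{Step 2: strips.}
A boundary vertex other than a base cannot have degree $1$, since the route could then be shortened. Nor can consecutive non-base vertices $y_0,\ldots,y_h$ have degrees $2,3,\ldots,3,2$. In that case the triangles at these vertices would replace $h+2$ steps by $h+1$. Hence, along each boundary path, any two vertices of degree $2$ are separated by one of degree at least $4$. The Gauss--Bonnet formula
\[
\sum_{\textup{interior}}(\deg-6)+\sum_{\textup{boundary}}(\deg-3)=6n-12
\]
now gives
\[
\sum_{\textup{interior}}(\deg-6)+\sum_{\substack{\textup{boundary,}\\ \textup{not base}}}\max\{\deg-4,0\}+\sum_{\textup{base}}\deg\leq10n.
\]
Call a vertex \textbf{regular} if it lies on the boundary, is not a base, and has degree at most $4$. The other vertices have total degree at most $70n$, and the number $\nu$ of interior vertices is at most $10n$. There are $P+2\nu+2n-4$ triangles, of which at least $P-n$ have a boundary edge. So at most $23n$ have none.

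Call a triangle \textbf{ordinary} if its vertices are regular and it has a boundary edge, necessarily just one. At most $93n$ triangles are not ordinary. The ordinary triangles, joined along their interior edges, form strips. No strip closes up, as it would then be the whole diagram and would contain a base. Both ends of a strip adjoin triangles which are not ordinary, so there are at most $140n$ strips.

Orient each strip. A \textbf{rung} is an interior edge which is followed in its strip by at least three triangles. There are at least $P-93n-280n\geq P/2$ rungs. A regular vertex lies on at most three interior edges, so we can select at least $P/10$ pairwise disjoint rungs.

\textbf{Step 3: rungs are non-trivial.}
Suppose that a rung with step $w$ joins $y$ to $y'$, where $y'=yw$ in some $Y_{k'}$. It then maps to $e(y,w)$. Cut the diagram along the rung, and keep the component containing the distinguished base. Its boundary again reads paths of the kind allowed in Step 1.

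If the three triangles following the rung have been discarded, we have lost at least three boundary edges and gained one. Otherwise we have gained at most two. But in that case one copy of the rung and the boundary edges of the three triangles form a subpath of length $4$ with spherical product, and we can shorten it by $3$. Both cases contradict the minimality of $P$.

By Lemma \ref{lem:colour}, a rung from $y$ to $y'$ with step $w$ therefore gives a vertex $z=y'w^{-1}$ with
\begin{equation}\label{eq:rung}
z\neq y,\qquad\chi(z)=\chi(y),\qquad\dist(z,y')\leq1.
\end{equation}

\textbf{Step 4: blocks and their costs.}
Starting from its base, divide the vertices of each circle of level $\ell$ into \textbf{blocks} of between $\ell$ and $2\ell$ consecutive vertices. If the distinguished circle has fewer than $\ell_k$ vertices, it forms a single \textbf{short} block, starting at $x$. Order the blocks linearly, compatibly with the indices of their graphs. Assign each selected rung to its end $y$ in the later block, or to either end if both lie in one block, and record at $y$ the vertex $z$ from \eqref{eq:rung}.

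For a block $\gamma$, let $a_\gamma$ be the number of rungs assigned to its vertices. Let $I_0$ index those with both ends in $\gamma$, and let $I_1$ index the rest. Partition $I_1$ according to the block containing the other end. Blocks are disjoint arcs, and the selected rungs are disjoint and leave $\gamma$ on the same side. So the pairs for $I_0$ and the partition of $I_1$ are non-crossing. Let $c_\gamma$ be the total cost of the sequences recorded on the parts of $I_1$. We claim that
\begin{equation}\label{eq:cost}
\sum_\gamma c_\gamma\leq72P.
\end{equation}

Fix a power of two $\ell$, and view the diagram as a subset of the sphere. Contract each of the $n_\ell$ blocks of level at least $\ell$ to a point. Keep only the selected rungs joining two distinct blocks, the earlier of which has level $\ell$. This gives a loopless plane multigraph. Group its edges into bundles, using the equivalence relation generated by bounding a bigon face. By Euler's formula there are at most $3n_\ell$ bundles.

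Each bundle splits into at most two runs which are consecutive along its later block. The first rung of a run contributes at most $\ell$ to the cost, for a total of at most $6\ell n_\ell$. Any other rung contributes at most $h+2\leq3h$, where $h$ is the distance along the earlier block between its end and the end of its predecessor. These two ends are cyclically consecutive among the edges of the multigraph at that block. So the distances $h$ on one block sum to at most $4\ell$. Altogether, level $\ell$ contributes at most $18\ell n_\ell$.

If this contribution is non-zero, then $n_\ell\geq2$, so at least half of the $n_\ell$ blocks are not short. A block of level $\ell'$ which is not short has at least $\ell'$ vertices, and the powers of two up to $\ell'$ sum to less than $2\ell'$. Summing over $\ell$ proves \eqref{eq:cost}.

\textbf{Step 5: finding a pattern.}
Let $L_\gamma$ be the level of $\gamma$ if $\gamma$ is not short, and $\min\{\ell_k,P\}$ if it is short. Then $L_\gamma\geq\ell_{k_0}$, the block $\gamma$ has at most $2L_\gamma$ vertices, and $\sum_\gamma L_\gamma\leq2P$. Since $\sum_\gamma a_\gamma\geq P/10$, it follows from \eqref{eq:cost} that some block satisfies
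\[
2L_\gamma\geq a_\gamma\geq\frac{L_\gamma}{40}+\frac{c_\gamma}{1440}.
\]
In particular $c_\gamma\leq3000L_\gamma$. By \eqref{eq:rung}, an $L_\gamma$-pattern occurs at the first vertex of $\gamma$. Proposition \ref{prop:forms} excludes this unless $\gamma$ is short. Thus $x\in B_k$.
\end{proof}

\subsection{Topological overlap of the groups}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:inj}, $\phi_k$ embeds $Z_k=\Fl(Y_k\setminus B_k)^{\leq q}$ as a subcomplex of $\Fl(G,T)$. By Theorem \ref{thm:exp} we have $\sTO^q(Z_k)\geq\varepsilon|Y_k|/(2q+2)$. Bounded degree complexes of dimension less than $q$ have bounded $\sTO^q$ \cite[Theorem 1.1(iii)]{Hu24}. So the $Z_k$, for large $k$, have dimension $q$ and form a topological expander.

Given a large $r$, take the largest $k$ with $|Y_k|\leq r$. As $|Y_{k+1}|/|Y_k|$ is bounded, $\sTO^q(Z_k)$ is at least a fixed multiple of $r$.
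\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:fp} and \ref{cor:Fn}]
Higman constructed a finitely presented group $\Gamma$ containing every finitely generated recursively presented group \cite{Hi}. For each $q$, embed the group $G$ of Theorem \ref{thm:main} in $\Gamma$, and choose $T_q\supseteq T$. Then $\Fl(G,T)$ is a subcomplex of $\Fl(\Gamma,T_q)$.

Now suppose that $G$ lies in the fundamental group of a finite simplicial complex whose universal cover $X$ is $(q-1)$-connected. An orbit map $G\to X^0$ is injective and Lipschitz. By cocompactness, spheres of dimension less than $q$ in $X$ can be filled with uniform control on diameters. The monotonicity theorem \cite[Theorem 1.2]{Hu24}, applied to the $q$-skeleton of $\Fl(G,T)$, therefore gives $\sTO^q_X(r)\simeq r$. For $q=2$ this applies to a Cayley $2$-complex of $\Gamma$. For Corollary \ref{cor:Fn}, embed $G$ in a group of type $F_{n+1}$ using \cite{BM}.
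\end{proof}

\end{document}
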